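# Continuum many complemented subspaces of the Schatten classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $1\le p\le\infty$, $p\ne2$, the Schatten class $C_p$ has continuum many pairwise non-isomorphic complemented subspaces. For $1<p<\infty$ twelve were known, and Schechtman asked whether there are infinitely many. Our subspaces have unconditional bases and lie in the block diagonal part $(\bigoplus_n C_p^n)_p$. For $1<p<\infty$ they are spanned by matrix units and are complemented by projections of norm at most $2$. We also prove Schechtman's conjecture that the unconditional version of $C_p$ does not embed in $C_p$ for $1\le p<2$.

## 1. Introduction

Let $C_p$ be the Schatten $p$-class on $\ell_2$, let $C_\infty$ be the space of compact operators, and let $C_p^n$ be the $n\times n$ version. Put $S_p=(\bigoplus_n C_p^n)_p$, a $1$-complemented subspace of $C_p$. For $p=\infty$, all $\ell_p$-sums are understood as $c_0$-sums. Scalars may be real or complex, and $p'$ is the conjugate exponent.

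### Previous results

Let $1<p<\infty$, $p\neq2$. Arazy and Lindenstrauss [AL] found nine isomorphism types of infinite-dimensional complemented subspaces of $C_p$. Schechtman [S, Theorem 1] found a tenth, $D_p=(\bigoplus_n\widetilde Z_p^n)_p$, where $\widetilde Z_p^n$ is the unconditional version of $C_p^n$, defined below. Taking direct sums, he obtained twelve types in $C_p$. Three of them, $\ell_p$, $D_p$ and $S_p$, are complemented in $S_p$.

I know of no later improvement of these counts. The space $L_p=L_p[0,1]$ has uncountably many types of complemented subspaces [BRS], but $L_p$ does not embed in $C_p$ [AL].

The remarks after Theorem 1 of [S] pose three questions. The first is called there the main problem.

1. Does $C_p$ have infinitely many types of infinite-dimensional complemented subspaces?
2. Are $\ell_p$, $D_p$ and $S_p$ the only such types in $S_p$?
3. Is $\widetilde Z_p$ isomorphic to a complemented subspace of $C_p$? Schechtman conjectured that it is not, and that for $1\le p<2$ it does not even embed.

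We answer all three, including at the endpoints $p=1,\infty$.

### Graph spaces

Let $G=(V,E)$ be a finite simple graph. For $2<p\le\infty$, let $X_p(G)$ be the space of scalar families $x=(x_e)_{e\in E}$ with norm
$$
\|x\|_{X_p(G)}=\|\sigma_x\|_{\ell_p(V)},\qquad \sigma_x(v)=\Big(\sum_{e\ni v}|x_e|^2\Big)^{1/2}.
$$
For $1\le q<2$, define
$$
\|y\|_{X_q(G)}^q=\min\Big\{\sum_{v\in V}\Big(\sum_{e\ni v}|y_{e,v}|^2\Big)^{q/2}:\ y_e=y_{e,u}+y_{e,v}\text{ for every edge }e=uv\Big\}.\tag{1}
$$
By the duality between subspaces and quotients, $X_q(G)^*=X_{q'}(G)$ isometrically under the pairing $\sum_e x_ey_e$. The edges form a $1$-unconditional basis. Subgraphs give $1$-complemented subspaces, and disjoint unions give $\ell_p$-sums.

Schechtman's space $\widetilde Z_p^n$ is $X_p(K_{n,n})$, and $\widetilde Z_p$ is the completion of $\bigcup_n\widetilde Z_p^n$.

### New results

**Theorem A.** *There are finite bipartite graphs $G_1,G_2,\dots$ such that the following holds for every $1\le p\le\infty$, $p\ne2$. For infinite $I\subseteq\mathbb N$, put*
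$$X_p(I)=\Big(\bigoplus_{k\in I}X_p(G_k)\Big)_p .$$

**(a)** *The space $X_p(I)$ is isometric to a $1$-complemented subspace of $D_p$. It is isomorphic to a $3$-complemented subspace of $S_p$, and hence of $C_p$. If $1<p<\infty$, this subspace can be taken to be the closed span of a set of matrix units, and the projection that deletes all other entries has norm at most $2$.*

**(b)** *For infinite $I,J\subseteq\mathbb N$, the following are equivalent:*

* *(i) $I\setminus J$ is finite;*
* *(ii) $X_p(I)$ is isomorphic to a complemented subspace of $X_p(J)$;*
* *(iii) $X_p(I)$ is isomorphic to a subspace (if $p<2$), or to a quotient (if $p>2$), of $\ell_p(X_p(J))$.*

**(c)** *The spaces $X_p(I)$ and $X_p(J)$ are isomorphic if and only if $I\triangle J$ is finite.*

**Corollary B.** *Let $1\le p\le\infty$, $p\neq2$, and let $X$ be $C_p$, $S_p$ or $D_p$. Then $X$ has exactly $2^{\aleph_0}$ isomorphism types of complemented subspaces. There are $2^{\aleph_0}$ such subspaces with unconditional bases, none of which is isomorphic to a complemented subspace of another. The algebra of bounded operators on $X$ has $2^{2^{\aleph_0}}$ closed ideals that are generated by projections.*

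**Theorem C.** *For $1\le q<2$, the space $\widetilde Z_q$ does not embed isomorphically in $C_q$. For $2<p\le\infty$, the space $\widetilde Z_p$ is not isomorphic to a quotient of $C_p$.*

### Method

Let $c_q(F)$ be the infimum of the distortions of linear embeddings of $F$ into $L_q$. For any $N$, we construct a graph $G$ for which $c_q(X_q(G))$ is as large as we wish, while $c_q(F)\le9$ for every subspace $F\subseteq X_q(G)$ of dimension at most $N$. A rapidly growing sequence of such graphs then gives Theorem A.

The graphs are a variant of the dense graphs without regular subgraphs of Pyber, Rödl and Szemerédi [PRS]. The new ingredients are a simultaneous orientation lemma (Section 3) and a submodularity estimate (Section 4).

We use without proof the duality and complex interpolation of Schatten classes, the contractivity of block diagonal compressions, Khintchine's inequality, Hall's marriage theorem, and the residual finiteness of free groups. We also use that $\ell_2$ and $\ell_q(L_q)$ embed isometrically in $L_q$.

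## 2. The graphs

An *orientation* of a graph assigns to each edge $e$ an endpoint $h(e)$, its *head*. The other endpoint is its *tail*. The *out-degree* of a vertex is the number of edges of which it is the tail.

Call $G=(V,E)$ **$\varepsilon$-sparse** if every $U\subseteq V$ has a subset $W$ with $|W|\le\varepsilon|U|$ such that the induced graph $G[U\setminus W]$ has an orientation with all out-degrees at most $3$. A disjoint union of $\varepsilon$-sparse graphs is $\varepsilon$-sparse.

**Lemma 1.** *Let $d\ge3$ and $g\ge2$ be integers, and let $0<\varepsilon<1$. There are integers $m_1,\dots,m_d$ with $m_1\ge d^2$ and $m_{i+1}=m_i^d$, and a finite bipartite graph $G$ with parts $A\neq\emptyset$ and $B_1\sqcup\dots\sqcup B_d$, such that:*

* *(G1) each $a\in A$ has exactly one neighbour in each $B_i$, the vertices of $B_i$ have degree at most $m_i$, and $|B_i|\le2|A|/m_i$;*
* *(G2) $G$ has no cycle of length at most $g$;*
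* *(G3) $G$ is $\varepsilon$-sparse.*

*Proof.* Choose $m_1\ge\max(d^2,800d/\varepsilon)$ and put $m_{i+1}=m_i^d$. Note that $m_{i+1}\ge m_1m_i^2$. Let $n$ be a large multiple of $m_d$. Take disjoint sets $A_0,B_1,\dots,B_d$ with $|A_0|=n$ and $|B_i|=n/m_i$. Then $\sum_{j\ge i}|B_j|\le2n/m_i$, and there are at most $2n$ vertices in all.

Choose $m_i$-to-one maps $\pi_i:A_0\to B_i$ independently and uniformly at random. Join each $a\in A_0$ to $\pi_1(a),\dots,\pi_d(a)$.

Given at most $n/2$ values of $\pi_j$, its value at another point equals a specified vertex with probability at most $2m_j/n$. Hence any $r\le n/2$ specified pairs in $A_0\cup B_1\cup\dots\cup B_i$ are all edges with probability at most $(2m_i/n)^r$.

Put $t_i=n/(400dm_i^2)$. For $1\le t\le t_i$, the probability that some $t$ vertices of $A_0\cup B_1\cup\dots\cup B_i$ span at least $2t$ edges is at most
$$
\binom{2n}{t}\binom{t^2}{2t}\Big(\frac{2m_i}{n}\Big)^{2t}
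\le\Big(\frac{2\mathrm e^3\,t\,m_i^2}{n}\Big)^t\le(8d)^{-t}.
$$
Summing over $t$ and $i$ shows that the following holds with probability at least $6/7$:

> $(*)$ For every $i$, every $U'\subseteq A_0\cup B_1\cup\dots\cup B_i$ with $|U'|\le t_i$ spans at most $2|U'|$ edges.

The expected number of cycles of length at most $g$ is at most $\sum_{r\le g}(2n)^r(2m_d/n)^r$, which does not depend on $n$. For large $n$ we can therefore fix an outcome that satisfies $(*)$ and has at most $n/2$ such cycles. Delete one vertex of $A_0$ from each of these cycles. Let $A$ be the rest of $A_0$, and let $G$ be the remaining graph. Since $|A|\ge n/2$, (G1) and (G2) hold.

To prove (G3), let $U$ be a set of vertices. Let $i\in\{0,\dots,d\}$ be least such that $\sum_{j>i}|B_j|\le\varepsilon|U|$, and put $W=U\cap\bigcup_{j>i}B_j$. If $i=0$, then $G[U\setminus W]$ has no edges. Otherwise, orient its edges that meet $B_i$ towards $B_i$. This contributes at most $1$ to each out-degree, and it deals with all the edges if $i=1$.

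If $i\ge2$, the minimality of $i$ gives
$$
|U|<\frac{2n}{\varepsilon m_i}\le\frac{2n}{\varepsilon m_1m_{i-1}^2}\le t_{i-1}.
$$
The edges not yet oriented lie in $U\cap(A\cup B_1\cup\dots\cup B_{i-1})$. By $(*)$, any $r$ of them have at least $r/2$ endpoints in total. Hall's theorem, applied with two copies of each vertex, assigns to each of these edges one of its endpoints so that no vertex is used more than twice. Take that endpoint as the tail. All out-degrees are now at most $3$. ∎

## 3. Small subspaces embed well in $L_q$

A sparse graph may have large average degree, and then it has no orientation with small out-degrees. The next lemma provides a substitute that works for a prescribed finite list of weights.

**Lemma 2.** *Let $M\ge2$ be an integer, let $G=(V,E)$ be $M^{-3}$-sparse, and let $\nu_1,\dots,\nu_M$ be probability vectors on $V$. There are a single orientation $h$ and functions $\nu_1',\dots,\nu_M':V\to[0,\infty)$ such that, for every $i$,*
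$$
\sum_v\nu_i'(v)\le10,\qquad\text{and}\qquad \nu_i(v)\le\nu_i'(h(e))\quad\text{whenever }v\in e\in E.
$$

*Proof.* Put $\nu=M^{-1}\sum_i\nu_i$, so that $\nu_i\le M\nu$. For $t\in\mathbb Z$ let
$$U_t=\{v:\ M^t\le\nu(v)<M^{t+2}\}.$$
Each vertex belongs to at most two of these sets. Choose $W_t\subseteq U_t$ with $|W_t|\le M^{-3}|U_t|$, and an orientation $h_t$ of $G[U_t\setminus W_t]$ with out-degrees at most $3$.

An edge is of the *first kind* if it can be written as $e=uv$ with $\nu(v)\ge M\nu(u)$. In that case put $h(e)=v$.

For any other edge $e$, the values of $\nu$ at its endpoints are positive and differ by a factor less than $M$. So we can fix $t=t(e)$ with $e\subseteq U_t$. If $e$ meets $W_t$, it is of the *second kind*, and we choose $h(e)\in e\cap W_t$. Otherwise it is of the *third kind*, and we put $h(e)=h_t(e)$.

Let $\zeta=\sum_tM^{t+3}\mathbf 1_{W_t}$. Then
$$
\sum_v\zeta(v)\le\sum_tM^t|U_t|\le\sum_t\sum_{v\in U_t}\nu(v)\le2.
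$$
Let $\rho_i(v)$ be the sum of $\nu_i(u)$ over the edges $uv$ of the third kind with head $v$. Each vertex is the tail of at most $6$ edges of the third kind, so $\sum_v\rho_i(v)\le6$. Thus
$$\nu_i'=\nu_i+\nu+\zeta+\rho_i$$
has total mass at most $10$.

Let $e$ have head $v$ and tail $u$. Clearly $\nu_i(v)\le\nu_i'(v)$. For the three kinds of edges we have, respectively,
$$
\nu_i(u)\le M\nu(u)\le\nu(v),\qquad
\nu_i(u)\le M\nu(u)<M^{t(e)+3}\le\zeta(v),\qquad
\nu_i(u)\le\rho_i(v).
$$
In each case $\nu_i(u)\le\nu_i'(v)$. ∎

**Proposition 3.** *Let $1\le q<2$, let $N\in\mathbb N$, and let $G$ be $25^{-3N}$-sparse. Every subspace $F\subseteq X_q(G)$ of dimension at most $N$ satisfies $c_q(F)\le9$.*

*Proof.* For an orientation $h$, define
$$
\|y\|_h^q=\sum_v\Big(\sum_{e:\,h(e)=v}|y_e|^2\Big)^{q/2}.
$$
This is the norm of an $\ell_q$-sum of Hilbert spaces, which embeds isometrically in $L_q$. By (1), $\|y\|_{X_q(G)}\le\|y\|_h$. It suffices to find $h$ such that $\|y\|_h\le9\|y\|_{X_q(G)}$ on $F$.

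The real dimension of $F$ is at most $2N$. Hence its unit sphere has a $\frac12$-net $y^1,\dots,y^M$ with $M=25^N$, repetitions being allowed. Choose an optimal splitting $(y^i_{e,v})$ of $y^i$ in (1), and put
$$\nu_i(v)=\Big(\sum_{e\ni v}|y^i_{e,v}|^2\Big)^{q/2}.$$
These are probability vectors. Let $h$ and $\nu_i'$ be given by Lemma 2.

Put $\beta=2/q-1>0$ and $r_i(v)=\sum_{e:\,h(e)=v}|y^i_e|^2$. With the convention $0/0=0$,
$$
\sum_v\frac{r_i(v)}{\nu_i'(v)^\beta}
=\sum_e\frac{|y_e^i|^2}{\nu_i'(h(e))^\beta}
\le2\sum_v\sum_{e\ni v}\frac{|y^i_{e,v}|^2}{\nu_i(v)^\beta}
=2\sum_v\nu_i(v)=2.
$$
Here each numerator vanishes whenever its denominator does. By Hölder's inequality,
$$
\|y^i\|_h^q=\sum_v\Big(\frac{r_i(v)}{\nu_i'(v)^\beta}\Big)^{q/2}\nu_i'(v)^{1-q/2}\le2^{q/2}\,10^{1-q/2}.
$$
Thus $\|y^i\|_h\le\sqrt{20}$ for every $i$. If $L$ is the maximum of $\|\cdot\|_h$ on the unit sphere of $F$, then $L\le\sqrt{20}+L/2$. Hence $L\le 2\sqrt{20}<9$. ∎

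## 4. The whole space embeds badly in $L_q$

It is known that $c_q(X_q(K_{n,n}))\to\infty$ for $1\le q<2$; see [HRS] and the proof of [S, Theorem 1]. Our graphs need a different argument, which uses all $d$ layers together.

**Proposition 4.** *Let $1\le q<2$, and let $G$ be a graph from Lemma 1 with $d\ge4/(2-q)$. Then*
$$c_q(X_q(G))\ge\tfrac1{12}\,d^{1/q-1/2}.$$

*Proof.* Put $\theta=q/2<1$. Let $T:X_q(G)\to L_q$ satisfy $\|y\|\le\|Ty\|\le K\|y\|$. Let $f_e$ be the image of the basis vector of the edge $e$. For $R\subseteq E$ define
$$
\Phi(R)=\int\Big(\sum_{e\in R}|f_e|^2\Big)^{\theta}.
$$
For independent random signs $\epsilon_e$ and scalars $a_e$, Khintchine's inequality gives
$$\mathbb E\Big|\sum\epsilon_ea_e\Big|^q\le\Big(\sum|a_e|^2\Big)^\theta\le3\,\mathbb E\Big|\sum\epsilon_ea_e\Big|^q.$$
Since the edge basis is $1$-unconditional, integration yields
$$
\|\mathbf 1_R\|_{X_q(G)}^q\le\Phi(R)\le3K^q\|\mathbf 1_R\|_{X_q(G)}^q.\tag{2}
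$$

Let $e_{a,i}$ be the edge from $a\in A$ to $B_i$. Put $E_i=\{e_{a,i}:a\in A\}$ and $E_{>i}=\bigcup_{j>i}E_j$. We apply (2) to three kinds of sets.

For the star $R_a=\{e_{a,1},\dots,e_{a,d}\}$, assign every edge to $a$ in (1). This gives
$$\Phi(R_a)\le3K^qd^\theta.\tag{3}$$
For $E_{>i}$, assign every edge to its endpoint outside $A$. By (G1),
$$
\Phi(E_{>i})\le3K^q\sum_{j>i}|B_j|m_j^\theta\le6K^q|A|\sum_{j>i}m_j^{\theta-1}.\tag{4}
$$
For a nonempty matching $\mathcal M$, we have $\|\mathbf 1_{\mathcal M}\|_{X_{q'}(G)}=(2|\mathcal M|)^{1/q'}$. By duality, $\|\mathbf 1_{\mathcal M}\|^q_{X_q(G)}\ge2^{1-q}|\mathcal M|$. So every matching satisfies
$$\Phi(\mathcal M)\ge|\mathcal M|/2.\tag{5}$$

For $e\notin R$, write $\Delta(e\mid R)=\Phi(R\cup\{e\})-\Phi(R)\ge0$. Since $t\mapsto t^\theta$ is concave, $\Phi$ is submodular: $\Delta(e\mid R)$ does not increase when $R$ is enlarged. Adding the edges of $R_a$ in the order $i=d,d-1,\dots,1$, we get
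$$
\Phi(R_a)\ge\sum_{i=1}^d\Delta(e_{a,i}\mid E_{>i}).\tag{6}
$$
For a matching $\mathcal M\subseteq E_i$, submodularity and (5) give
$$
\sum_{e\in\mathcal M}\Delta(e\mid E_{>i})\ge\Phi(\mathcal M\cup E_{>i})-\Phi(E_{>i})\ge\frac{|\mathcal M|}2-\Phi(E_{>i}).
$$
The set $E_i$ consists of vertex-disjoint stars with at most $m_i$ edges each, so it can be partitioned into $m_i$ matchings. Therefore
$$
\sum_{a\in A}\Delta(e_{a,i}\mid E_{>i})\ge\frac{|A|}2-m_i\Phi(E_{>i}).\tag{7}
$$
Sum (6) over $a$, use (3), (7) and (4), and divide by $|A|$. The result is
$$
3K^qd^\theta\ge\frac d2-6K^q\sum_{i<j}m_im_j^{\theta-1}.
$$
Since $d(1-\theta)\ge2$, for $i<j$ we have $m_im_j^{\theta-1}\le m_i^{1-d(1-\theta)}\le1/m_i\le d^{-2}$. So the last sum is at most $1/2$, and
$$d/2\le3K^q(d^\theta+1)\le6K^qd^\theta.$$
Thus $K^q\ge d^{1-q/2}/12$, which proves the proposition. ∎

## 5. Complemented copies in Schatten classes

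It is known that bipartite graphs without short cycles give unconditional families of matrix units; see [HNO] and [N]. We need constants independent of $p$, so we include a proof. For finite sets $A,B$, write $C_p(A,B)$ for the $A\times B$ matrices with the Schatten norm.

**Lemma 5.** *Let $G$ be a bipartite graph with parts $A,B$ and no cycle of length at most $2k$. Let $p\ne2$ satisfy $\max(p,p')\le2k$. Let $\iota:X_p(G)\to C_p(A,B)$ be extension by zero, and let $\rho:C_p(A,B)\to X_p(G)$ be restriction to the edges. Then $\rho\iota$ is the identity and $\|\iota\|\,\|\rho\|\le2$. More precisely, for $p>2$,*
$$\|\iota\|\le2^{1-1/p},\qquad\|\rho\|\le2^{1/p}.$$

*Proof.* Under the entrywise bilinear pairings, taking adjoints interchanges $\iota$ and $\rho$ and replaces $p$ by $p'$. So assume $2<p\le2k$; in particular $k\ge2$. It suffices to treat complex scalars.

For a matrix $Y$, Jensen's inequality gives $\sum_a(YY^*)_{aa}^{p/2}\le\|Y\|_p^p$. The same holds for $Y^*Y$. Hence $\|\rho\|\le2^{1/p}$.

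Put
$$H_x=\begin{pmatrix}0&\iota x\\(\iota x)^*&0\end{pmatrix},$$
so that $\|H_x\|_p=2^{1/p}\|\iota x\|_p$.

*The case $p=2k$.* Expand $\operatorname{tr}H_x^{2k}$ as a sum over closed walks of length $2k$ in $G$. By the assumption on cycles, each such walk traces a tree. Root this tree at the starting vertex, and record whether each step moves away from the root or towards it. This gives a Dyck path, and hence a rooted plane tree $\tau$ with $k$ edges. The walk is the image of the contour walk of $\tau$ under a graph homomorphism $\phi:\tau\to G$.

The pair $(\tau,\phi)$ determines the walk, and the contribution of the walk is $\prod_{f\in E(\tau)}|x_{\phi(f)}|^2$. There are at most $4^k$ choices of $\tau$.

Put $w=\sigma_x^2$. We claim that for each $\tau$,
$$
\sum_{\phi}\prod_{f\in E(\tau)}|x_{\phi(f)}|^2\le\sum_vw(v)^k.\tag{8}
$$
This is a weighted form of an inequality of Sidorenko [Si]. To prove it, consider only homomorphisms with nonzero contribution, and give them the masses
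$$
\mu(\phi)=\prod_{f\in E(\tau)}|x_{\phi(f)}|^2\prod_{z\in V(\tau)}w(\phi(z))^{1-\deg z}.
$$
Root $\tau$ at any vertex $z_0$, and write $z^-$ for the parent of $z$. Then
$$
\mu(\phi)=w(\phi(z_0))\prod_{z\ne z_0}\frac{|x_{\phi(z^-)\phi(z)}|^2}{w(\phi(z^-))}.
$$
Summing out the leaves one at a time shows that $\mu\{\phi:\phi(z_0)=v\}=w(v)$, for every $z_0$ and $v$. Since $\sum_z(\deg z-1)=k-1$, the arithmetic-geometric mean inequality gives
$$
\prod_zw(\phi(z))^{\deg z-1}\le\sum_z\frac{\deg z-1}{k-1}\,w(\phi(z))^{k-1}.
$$
Integrating this against $\mu$ proves (8). Thus $\|H_x\|_{2k}\le2\|x\|_{X_{2k}(G)}$, that is,
$$\|\iota x\|_{2k}\le2^{1-1/(2k)}\|x\|_{X_{2k}(G)}.$$

*The case $2<p<2k$.* Let $\|x\|_{X_p(G)}=1$. For $x_e\ne0$, put $s_e=\max_{v\in e}\sigma_x(v)$. On the strip $0\le\operatorname{Re}z\le1$ define
$$
x(z)_e=x_e\,s_e^{\,p\left(\frac{1-z}2+\frac z{2k}\right)-1},
$$
and let $x(z)_e=0$ if $x_e=0$. For $\operatorname{Re}z=0$,
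$$
\|\iota x(z)\|_2^2=\sum_e|x_e|^2s_e^{p-2}\le\sum_v\sigma_x(v)^p=1.
$$
For $\operatorname{Re}z=1$, the real part of the exponent is $p/(2k)-1<0$, so $\sigma_{x(z)}(v)\le\sigma_x(v)^{p/(2k)}$. Hence $\|x(z)\|_{X_{2k}(G)}\le1$ and $\|\iota x(z)\|_{2k}\le2^{1-1/(2k)}$.

Choose $\lambda\in(0,1)$ with $1/p=(1-\lambda)/2+\lambda/(2k)$. Then $x(\lambda)=x$, and interpolation gives
$$\|\iota x\|_p\le2^{\lambda(1-1/(2k))}\le2^{1-1/p}.\qquad∎$$

At the endpoints we pass to a covering graph and remove a few large singular values. This is a finite-dimensional counterpart of the Haagerup-Pisier inequality for free generators [HP].

**Lemma 6.** *Let $G=(V,E)$ be any finite bipartite graph with $E\neq\emptyset$, and let $p\in\{1,\infty\}$. For some $n$ there are operators $\alpha:X_p(G)\to C_p^n$ and $\beta:C_p^n\to X_p(G)$ with $\beta\alpha=\mathrm{id}$ and $\|\alpha\|\,\|\beta\|\le3$.*

*Proof.* By duality, assume $p=\infty$. We may use rectangular matrices, since they can be padded with zeros. Let $A,B$ be the parts of $G$. Let $x^1,\dots,x^M$ be a $\frac1{10}$-net in the unit sphere of $X_\infty(G)$. Choose $k\ge2$ so that
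$$\eta:=M|V|(8/9)^{2k}\le\frac1{6|E|^2}.$$

By residual finiteness of free groups, there are a finite group $\Gamma$ and elements $(g_e)_{e\in E}$ of $\Gamma$ such that no nonempty reduced word of length at most $2k$ in them equals the identity. Form a bipartite graph $\widetilde G$ with parts $A\times\Gamma$ and $B\times\Gamma$ by joining $(a,\gamma)$ to $(b,\gamma g_e)$, for each edge $e=ab$ and each $\gamma\in\Gamma$. A cycle in $\widetilde G$ gives a reduced word of the same length that equals the identity. So $\widetilde G$ has no cycle of length at most $2k$.

Let $U_e$ be the $(A\times\Gamma)\times(B\times\Gamma)$ matrix with entries $1$ at the $|\Gamma|$ edges above $e$, and $0$ elsewhere. Then $\|U_e\|_\infty=1$. Define
$$
Ux=\sum_ex_eU_e,\qquad (RY)_e=|\Gamma|^{-1}\operatorname{tr}(U_e^*Y).
$$
We have $RU=\mathrm{id}$. For $a\in A$, the vector $((RY)_e)_{e\ni a}$ is an average of subvectors of the rows $(a,\gamma)$ of $Y$. The same holds with columns for $b\in B$. Therefore $\|RY\|_{X_\infty(G)}\le\|Y\|_\infty$.

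Lemma 5, applied to $\widetilde G$, gives $\|Ux^i\|_{2k}^{2k}\le2^{2k}|V||\Gamma|$. So $Ux^i$ has at most $|V||\Gamma|(8/9)^{2k}$ singular values greater than $9/4$. Let $Q$ be the orthogonal projection onto the span of the corresponding right singular vectors, for all $i$ together. Then $\operatorname{rank}Q\le\eta|\Gamma|$.

Put $\alpha x=(Ux)(1-Q)$. We have $\|\alpha x^i\|_\infty\le9/4$ for all $i$, so $\|\alpha\|\le\frac94\cdot\frac{10}9=\frac52$. For a unit vector $x$ and any edge $e$,
$$
|(x-R\alpha x)_e|=|\Gamma|^{-1}\big|\operatorname{tr}(U_e^*(Ux)Q)\big|\le\eta\|Ux\|_\infty\le\eta|E|.
$$
Hence $\|\mathrm{id}-R\alpha\|\le\eta|E|^2\le1/6$. The operator $\beta=(R\alpha)^{-1}R$ has norm at most $6/5$ and satisfies $\beta\alpha=\mathrm{id}$. ∎

## 6. Proofs of Theorem A and Corollary B

Put $N_0=1$. Given $N_{k-1}$, let $G_k$ be a graph from Lemma 1 with parameters
$$
d=d_k=(3N_{k-1})^k,\qquad g=2k,\qquad\varepsilon=25^{-3N_{k-1}}.
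$$
Let $N_k$ be its number of edges. Then $N_k=\dim X_p(G_k)\ge d_k>N_{k-1}$. These choices do not depend on $p$.

For infinite $I$, choosing one edge from each $G_k$, $k\in I$, gives a complemented copy of $\ell_p$ in $X_p(I)$ (of $c_0$ if $p=\infty$). So adding a finite-dimensional summand does not change the isomorphism type of $X_p(I)$. In particular, for infinite $I$ and $J$,
$$
X_p(I)\cong X_p(J)\quad\text{if }I\triangle J\text{ is finite.}\tag{9}
$$

**Proof of (a).** Each $G_k$ is a subgraph of some $K_{n_k,n_k}$, and we may take $n_1<n_2<\cdots$. This gives the assertion about $D_p$.

For $p\in\{1,\infty\}$, apply Lemma 6 to each $G_k$, $k\in I$, with the normalization $\|\alpha\|=1$. By padding with zeros, we may use a different diagonal block of $S_p$ for each $k$. The direct sums of these operators factor the identity of $X_p(I)$ through $S_p$ with constant $3$.

For $1<p<\infty$, (9) allows us to assume that $2k\ge\max(p,p')$ for all $k\in I$. Regard the edges of the graphs $G_k$, $k\in I$, as matrix positions in distinct diagonal blocks of $S_p$. By Lemma 5, the corresponding matrix units span a copy of $X_p(I)$. The projection that deletes all other entries is a block diagonal compression followed by the maps $\iota\rho$ on the blocks. Its norm is at most $2$.

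**Proof of (b).** If (i) holds, then $X_p(I)\cong X_p(I\cap J)$ by (9), and (ii) follows. Clearly (ii) implies (iii).

Assume (iii). Passing to duals if $p>2$, we obtain an embedding of $X_q(I)$ into $\ell_q(X_q(J))$ with some distortion $K$, where $q=\min(p,p')\in[1,2)$.

We claim that if $k\notin J$, then
$$
c_q(F)\le18N_{k-1}\quad\text{for every }F\subseteq\ell_q(X_q(J))\text{ with }\dim F\le N_k.\tag{10}
$$
Indeed, the projection onto a large enough finite set of summands has distortion at most $2$ on $F$. So $F$ embeds with distortion at most $2$ into $X_q(G')\oplus_qF''$, where:

* $G'$ is a finite disjoint union of copies of graphs $G_j$ with $j<k$;
* $G''$ is a finite disjoint union of copies of graphs $G_j$ with $j>k$;
* $F''\subseteq X_q(G'')$ has dimension at most $N_k$.

The space $X_q(G')$ is an $\ell_q$-sum of spaces of dimension at most $N_{k-1}$. Each of these is $N_{k-1}$-isomorphic to a Hilbert space, so $c_q(X_q(G'))\le N_{k-1}$. The graph $G''$ is $25^{-3N_k}$-sparse, so $c_q(F'')\le9$ by Proposition 3. Thus $c_q(F)\le2\max(N_{k-1},9)$, which proves (10).

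Now let $k\in I\setminus J$ satisfy $d_k\ge4/(2-q)$. Apply (10) to the image of $X_q(G_k)$, and compare with Proposition 4:
$$
\tfrac1{12}(3N_{k-1})^{k(1/q-1/2)}\le c_q(X_q(G_k))\le18KN_{k-1}.
$$
This fails for all large $k$. Hence $I\setminus J$ is finite.

**Proof of (c).** One direction is (9). The other follows by applying (b) to the pairs $(I,J)$ and $(J,I)$. ∎

**Proof of Corollary B.** Let $\mathcal A$ be a family of $2^{\aleph_0}$ infinite subsets of $\mathbb N$ with pairwise finite intersections. By Theorem A, for each $I\in\mathcal A$ there is a projection $P_I$ on $X$ with range isomorphic to $X_p(I)$. None of these ranges is isomorphic to a complemented subspace of another. A separable Banach space has at most $2^{\aleph_0}$ closed subspaces, so the count is exact.

For nonempty $\mathcal B\subseteq\mathcal A$, let $\mathcal J_{\mathcal B}$ be the closed ideal generated by $\{P_J:J\in\mathcal B\}$. Suppose that $I\in\mathcal A$ and $P_I\in\mathcal J_{\mathcal B}$. Then some operator $T=\sum_{r=1}^mU_rP_{J_r}V_r$, with $J_r\in\mathcal B$, is so close to $P_I$ that $P_IT$ is invertible on the range of $P_I$. So $X_p(I)$ is isomorphic to a complemented subspace of $\bigoplus_{r\le m}X_p(J_r)$, and hence of $\ell_p(X_p(J_1\cup\dots\cup J_m))$.

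By Theorem A(b), the set $I\setminus(J_1\cup\dots\cup J_m)$ is finite. This forces $I=J_r$ for some $r$, so $I\in\mathcal B$. The $2^{2^{\aleph_0}}$ ideals $\mathcal J_{\mathcal B}$ are therefore distinct. ∎

## 7. Proof of Theorem C

The next lemma uses a gliding hump decomposition of the kind introduced in [AL]. The point is that its conclusion does not depend on $L$.

**Lemma 7.** *Let $1\le q<2$. Let $(z_j)$ be a sequence in the unit ball of $C_q$ such that, for some $L$, we have $\|\sum_ja_jz_j\|_q\le L\|a\|_2$ for all finitely supported $a$. Then for every $m$ there are $j_1<\dots<j_m$ with $\|\sum_{r=1}^mz_{j_r}\|_q\le3\sqrt m$.*

*Proof.* Let $P_t$ be the projection of $\ell_2$ onto the first $t$ coordinates, and let $Q_t=1-P_t$. Put $\delta=1/(2m)$. We claim that for some $t$, we have $\|Q_tz_jQ_t\|_q\le\delta$ for all large $j$.

Otherwise we can choose inductively $j_1<j_2<\cdots$ and projections $R_r$ onto disjoint finite intervals of coordinates such that $\|R_rz_{j_r}R_r\|_q>\delta$. With independent random signs, block diagonal compression and Jensen's inequality give
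$$
L^qN^{q/2}\ge\mathbb E\Big\|\sum_{s\le N}\epsilon_sz_{j_s}\Big\|_q^q
\ge\sum_{r\le N}\mathbb E\Big\|\sum_{s\le N}\epsilon_sR_rz_{j_s}R_r\Big\|_q^q\ge N\delta^q.
$$
This is false for large $N$, which proves the claim.

Fix such a $t$. Write $z_j=u_j+v_j+Q_tz_jQ_t$, where $u_j=P_tz_j$ and $v_j=Q_tz_jP_t$. The products $u_ju_i^*$ and $v_i^*v_j$ are $t\times t$ matrices. The sequence $(z_j)$ is weakly null, being a bounded linear image of the basis of $\ell_2$. So for fixed $i$, both products tend to $0$ as $j\to\infty$.

Pass to a subsequence along which both products tend to $0$ as $i,j\to\infty$ with $i\ne j$, and along which $u_ju_j^*\to h$ and $v_j^*v_j\to h'$. For $j_1<\dots<j_m$ in this subsequence and $j_1\to\infty$,
$$
\Big\|\sum_ru_{j_r}\Big\|_q^q=\operatorname{tr}\Big(\sum_{r,s}u_{j_r}u_{j_s}^*\Big)^{q/2}\longrightarrow m^{q/2}\operatorname{tr}h^{q/2}\le m^{q/2}.
$$
The same bound holds for the $v_{j_r}$. Hence $\limsup\|\sum_rz_{j_r}\|_q\le2\sqrt m+\frac12<3\sqrt m$. ∎

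**Proof of Theorem C.** Suppose that $T:\widetilde Z_q\to C_q$ satisfies $\|y\|\le\|Ty\|_q\le K\|y\|$. Fix $n$. Let $y_j$ be the matrix with ones in the first $n$ entries of column $j$ and zeros elsewhere. Assigning the entries in (1) to columns, and then to rows, gives
$$
\|y_j\|\le\sqrt n,\qquad\Big\|\sum_ja_jy_j\Big\|\le n^{1/q}\|a\|_2.
$$
Apply Lemma 7 to $z_j=Ty_j/(K\sqrt n)$ with $m=n$. It shows that the $n\times n$ all-ones matrix $\mathbf 1$ satisfies $\|\mathbf 1\|_{\widetilde Z_q^n}\le3Kn$.

On the other hand, $\|\mathbf 1\|_{\widetilde Z_{q'}^n}=(2n)^{1/q'}\sqrt n$, so duality gives $\|\mathbf 1\|_{\widetilde Z_q^n}\ge\frac12n^{1/q+1/2}$. Since $q<2$, these two bounds are incompatible for large $n$. The assertion for $p>2$ follows by duality. ∎
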